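\documentclass[final,1p,times]{elsarticle}

\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\xc}{xc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\stab}{\mathrm{STAB}}
\newcommand{\corr}{\mathrm{CORR}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{frontmatter}

\title{Small Extended Formulations Do Not Beat Sherali--Adams on Any Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every graph, the Sherali--Adams hierarchy approximates the cut polytope essentially as well as any
linear program does. If some extended formulation with $N$ inequalities approximates the polytope within a factor
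$\alpha$, then the Sherali--Adams relaxation of degree $O_\eps(\log N)$ \emph{of the same graph} approximates it within
$(1+\eps)\alpha$. The logarithm is best possible, and a version of the result holds for the marginal polytopes of all
hypergraphs. Earlier comparisons of this kind had to pass to a larger instance. The main new ingredient is a
decomposition of the convolution of two nonnegative functions on the cube, after arbitrarily weak noise, into
nonnegative functions of few variables. As an application, we determine how large a linear program must be to
approximate the stable set polytope of a given $n$-node graph within a factor $\alpha \le n^{1/2-\Omega(1)}$. In the
worst case the answer is $2^{n/\alpha^{2+o(1)}}$.
\end{abstract}

\end{frontmatter}

\section{Introduction}

\noindent
An extended formulation describes a polyhedron $Q$ as an affine image of another polyhedron. The least number of facets
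that the latter can have is the \emph{extension complexity} $\xc(Q)$. Fiorini et al.~\cite{FMPTW} proved that this
number is exponential for the correlation polytope $\corr(n)$. Kaibel and Weltge~\cite{KW} gave a short proof of the
bound $1.5^n$, and approximations were treated in~\cite{BFPSt,BM}. These results concern the complete graph. We ask
what extended formulations can achieve for an \emph{arbitrary} graph or hypergraph, when the formulation may be tailored
to it.

For $S \subseteq [n] := \{1,\dotsc,n\}$ let $\chi_S(y) := \prod_{i \in S} y_i$. For a nonempty family $H$ of nonempty
subsets of $[n]$, consider
\[
    P_H := \conv \big\{ (\chi_S(y))_{S \in H} : y \in \cube \big\} \subseteq \R^H .
\]
If $H$ is the edge set of a graph, then $P_H$ is its cut polytope, centered at the barycenter of the vertices. For
$K_{n+1}$ it is affinely isomorphic to $\corr(n)$~\cite{DeSimone}. If $H$ consists of the nonempty subsets of the
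scopes of a Boolean constraint satisfaction problem, then $P_H$ is the associated marginal polytope. The standard
relaxations of $P_H$ are the polytopes $\SA_d(H)$ of Sherali and Adams~\cite{SA}, which ask for consistent probability
distributions on all sets of $d$ variables.

Chan, Lee, Raghavendra and Steurer~\cite{CLRS} discovered that lower bounds for $\SA_d$ can be transferred to arbitrary
linear programs. The strongest result of this type that we know of for linear programs is due to Kothari, Meka and
Raghavendra~\cite{KMR} and builds on~\cite{GLMWZ}. It turns a lower bound on the degree for $n$ variables into a lower
bound on the size for $n^{O(1)}$ variables. Very recently, Kothari and Lin~\cite{KL} obtained a transfer from sums of
squares to semidefinite programs that, for linear degree, increases the number of variables only by a factor
$O(\log^2 n)$. All of these arguments hide the hard instance at a random place inside a larger one. They therefore do
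not compare the two kinds of relaxations on one and the same graph.

The purpose of this paper is to make that comparison. We prove that for every graph $H$, every polyhedron $Q$ and every
$\eps > 0$,
\begin{equation}
    \label{eq:intro}
    P_H \subseteq Q \subseteq \alpha P_H
    \quad \Longrightarrow \quad
    \SA_d(H) \subseteq (1+\eps)\,\alpha P_H \quad \text{for } d \ge C_\eps \log \xc(Q).
\end{equation}
Conversely, $\SA_d(H)$ has an extended formulation of size $n^{O(d)}$. Thus, up to the factor $1+\eps$ in the quality,
the Sherali--Adams degree determines the logarithm of the size of the best linear relaxation of every cut polytope
within a factor $O_\eps(\log n)$. In particular, any formulation of polynomial size, however hard to find, can be
replaced by an explicit one of quasi-polynomial size. We derive~\eqref{eq:intro} from a geometric statement about all
families $H$ (Theorem~\ref{thm:main}): a small relaxation of $P_H$ contains almost all sign changes of every slightly
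shrunken Sherali--Adams point. Besides Farkas' lemma and Bonami's inequality, the proof uses only an elementary
estimate for a single coordinate (Lemma~\ref{lem:step}), which is the new part.

Since nothing is lost by enlarging the instance, the theorem yields optimal exponents. Bazzi, Fiorini, Pokutta and
Svensson~\cite{BFPSv} showed that the stable set polytope of every $n$-node graph has a relaxation of linear size with
ratio $2\sqrt{n}$, and that no constant ratio is achievable in polynomial size. We show that the exponent $1/2$ cannot be
lowered even in size $2^{n^{o(1)}}$, and we determine the trade-off between size and ratio (Theorem~\ref{thm:stable}).

\section{The Main Proof}
\label{sec:proof}

\noindent
All functions are real-valued functions on $\cube$, and $\E$ refers to the uniform distribution. We write $yz$ for the
coordinatewise product of $y,z \in \cube$, and we use the notation
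\[
    \|f\|_r := (\E |f|^r)^{1/r}, \qquad
    \hat f(S) := \E [f \chi_S], \qquad
    \|\hat f\|_1 := \sum_{S} |\hat f(S)|, \qquad
    (f * g)(z) := \E_y [f(y) g(yz)] .
\]
Recall that $\widehat{f*g} = \hat f \, \hat g$. For $\rho \in [0,1]$, the operator $T^{(i)}_\rho$ averages a function
over flipping coordinate $i$ with probability $(1-\rho)/2$. The \emph{noise operator}
$T_\rho := T^{(1)}_\rho \dotsm T^{(n)}_\rho$ preserves nonnegativity and multiplies $\hat f(S)$ by $\rho^{|S|}$.
Bonami's inequality~\cite{Bonami} (see also~\cite[Ch.~9]{ODonnell}) states that
\begin{equation}
    \label{eq:bonami}
    \sum_S (r-1)^{|S|} \hat f(S)^2 \le \|f\|_r^2 \qquad \text{for } 1 \le r \le 2 .
\end{equation}

We first decompose a convolution with respect to one coordinate, then iterate over all coordinates, and finally turn to
polyhedra. Fix $\eps \in (0,1)$ and set
\[
    \delta := \frac{\eps}{4}, \qquad r := 2 - \delta, \qquad M := \Big\lceil \frac{32}{\delta^2} \Big\rceil, \qquad
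    D_0 := \frac{\delta}{8 \cdot 4^M}, \qquad w := 1 + \frac{\delta D_0}{4} .
\]
What matters is that $w = w(\eps) > 1$ does not depend on $n$.

\begin{lemma}
    \label{lem:step}
    For all nonnegative functions $f,g$ and every $i \in [n]$, there are nonnegative functions
    $f_1,f_2,f_3,g_1,g_2,g_3$ with
    \begin{gather}
        \label{eq:identity}
        T^{(i)}_{1-\delta} (f * g) = f_1 * g_1 + f_2 * g_2 + f_3 * g_3 , \\
        \label{eq:potential}
        \|f_1\|_r \|g_1\|_r + \|f_2\|_r \|g_2\|_r + w \, \|f_3\|_r \|g_3\|_r \le \|f\|_r \|g\|_r .
    \end{gather}
    The functions $f_1,f_2,g_1,g_2$ do not depend on coordinate $i$, and none of the six functions depends on a
    coordinate on which neither $f$ nor $g$ depends.
\end{lemma}
\begin{proof}
    We may assume that neither $f$ nor $g$ is identically zero. Write
    \[
        f = a \cdot (1 + s y_i), \qquad g = b \cdot (1 + t y_i),
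    \]
    where $a,b \ge 0$ and $s,t \in [-1,1]$ are functions of the other coordinates. We put $s = 0$ where $a = 0$, and
    $t = 0$ where $b = 0$. By scaling we may assume $\|a\|_r = \|b\|_r = 1$. With $s' := \sqrt{1-\delta}\, s$ and
    $t' := \sqrt{1-\delta}\, t$ we have
    \[
        T^{(i)}_{1-\delta}(f*g) = a * b + y_i \cdot \big( (a s') * (b t') \big).
    \]
    For a number $\lambda \in [0,1]$ to be chosen, let $\sigma := \max\{\lambda, |s'|\}$ and
    $\tau := \max\{\lambda,|t'|\}$, and define
    \begin{align*}
        f_1 &:= \tfrac12 a (1+\sigma), & f_2 &:= \tfrac12 a (1-\sigma), & f_3 &:= a (\sigma + s' y_i), \\
        g_1 &:= b (1-\tau), & g_2 &:= b (1+\tau), & g_3 &:= b (\tau + t' y_i).
    \end{align*}
    These functions are nonnegative and depend only on the permitted coordinates. Equation~\eqref{eq:identity} follows
    by adding
    \[
        f_1 * g_1 + f_2 * g_2 = a*b - (a\sigma) * (b\tau)
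        \quad \text{and} \quad
        f_3 * g_3 = (a\sigma) * (b\tau) + y_i \cdot \big( (a s') * (b t') \big).
    \]
    It remains to find a $\lambda$ for which~\eqref{eq:potential} holds.

    For $\xi \in [-1,1]$ let
    \[
        \varphi(\xi) := \frac{(1+\xi)^r + (1-\xi)^r}{2} - 1 = \sum_{j \ge 1} \binom{r}{2j} \xi^{2j} .
    \]
    Since $7/4 \le r < 2$, all coefficients of this series are positive, the first is at least $1/2$, and their sum is
    $2^{r-1} - 1 \le 1$. Hence $\xi^2/2 \le \varphi(\xi) \le \xi^2$ and
    $\varphi(\sqrt{1-\delta}\,\xi) \le (1-\delta)\varphi(\xi)$. We abbreviate $\E_a[h] := \E[a^r h]$ and
    $\E_b[h] := \E[b^r h]$, which are expectations with respect to probability measures, and set
    \[
        A := \E_a[\varphi(s)], \qquad B := \E_b[\varphi(t)], \qquad D := A + B .
    \]
    Then $A,B \in [0,1]$, $\|f\|_r^r = 1 + A$ and $\|g\|_r^r = 1+B$.

    If $D = 0$, then $s = t = 0$, and $\lambda = 0$ gives equality in~\eqref{eq:potential}. If $D \ge D_0$, take
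    $\lambda = 1$, so that $g_1 = f_2 = 0$. We have
    $\|f_3\|_r^r \le 1 + (1-\delta) A \le (1+A) e^{-\delta A/2}$, and similarly for $g_3$. Thus
    $\|f_3\|_r\|g_3\|_r \le e^{-\delta D_0/4} \|f\|_r \|g\|_r \le \|f\|_r\|g\|_r / w$.

    From now on assume $0 < D < D_0$. We will choose $\lambda$ among the $M$ numbers $2^m \sqrt{8D/\delta}$ with
    $m = 0,\dotsc,M-1$. Each of them satisfies
    \begin{equation}
        \label{eq:range}
        8D/\delta \le \lambda^2 \le D/(4D_0) < 1 .
    \end{equation}

    First, we bound the first two terms of~\eqref{eq:potential}. Let $u := \sigma - \lambda$ and
    $u' := \tau - \lambda$, and put $X_\pm := \|a(1 \pm u)\|_r$ and $Y_\pm := \|b(1 \pm u')\|_r$. We have
    $1 \pm \sigma \le (1 \pm \lambda)(1 \pm u)$, and likewise for $\tau$. Since $X_+ \ge X_-$ and $Y_+ \ge Y_-$, this
    gives
    \[
        \|f_1\|_r \|g_1\|_r + \|f_2\|_r \|g_2\|_r
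        \le (1-\lambda^2) \, \frac{X_+ Y_- + X_- Y_+}{2}
        \le (1-\lambda^2) \, \frac{X_+ + X_-}{2} \cdot \frac{Y_+ + Y_-}{2} .
    \]
    By convexity, $((X_+ + X_-)/2)^r \le 1 + \E_a[\varphi(u)] \le 1 + A_1$, where
    $A_1 := \E_a[\varphi(s') \ind_{|s'| > \lambda}]$. With $B_1$ defined in the same way, we obtain
    \begin{equation}
        \label{eq:common}
        \|f_1\|_r \|g_1\|_r + \|f_2\|_r \|g_2\|_r \le (1-\lambda^2) \big( (1+A_1)(1+B_1) \big)^{1/r} .
    \end{equation}

    Second, averaging over $y_i$ shows that
    \begin{equation}
        \label{eq:rest}
        \|f_3\|_r \|g_3\|_r = \lambda^2 \big( (1+A_2)(1+B_2) \big)^{1/r},
    \end{equation}
    where
    \[
        A_2 := \E_a \Big[ \varphi(s'/\lambda) \, \ind_{|s'| \le \lambda}
        + \big( 2^{r-1} (|s'|/\lambda)^r - 1 \big) \ind_{|s'| > \lambda} \Big] \ge 0
    \]
    and $B_2$ is defined analogously.

    Third, we choose $\lambda$. Let $\kappa_\lambda(\xi) := \min\{|\xi|/\lambda, \lambda/|\xi|\}^\delta$, with
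    $\kappa_\lambda(0) := 0$. For $|\xi| \le \lambda$, the power series of $\varphi$ gives
    \[
        \lambda^2 \varphi(\xi/\lambda) \le \varphi(\xi) + \xi^2 (\xi/\lambda)^2
        \le \varphi(\xi) + \xi^2 \kappa_\lambda(\xi).
    \]
    For $|\xi| > \lambda$ we have $\lambda^2 2^{r-1} (|\xi|/\lambda)^r \le 2 \xi^2 \kappa_\lambda(\xi)$. Therefore,
    \[
        A_1 + \lambda^2 A_2 \le \E_a[\varphi(s')] + 2\, \E_a[s'^2 \kappa_\lambda(s')]
        \le (1-\delta) A + 2\, \E_a[s'^2 \kappa_\lambda(s')] .
    \]
    For fixed $\xi$, the sum of $\kappa_\lambda(\xi)$ over our $M$ candidates is at most
    $2/(1-2^{-\delta}) \le 4/\delta$. As $\E_a[s'^2] \le 2A$, the average of $2\,\E_a[s'^2 \kappa_\lambda(s')]$ over
    the candidates is at most $16A/(\delta M) \le \delta A/2$. The same estimates hold for $B$. Hence some candidate
    satisfies
    \begin{equation}
        \label{eq:choice}
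        (A_1 + B_1) + \lambda^2 (A_2 + B_2) \le (1 - \delta/2) D .
    \end{equation}

    We fix this $\lambda$. By~\eqref{eq:range} and~\eqref{eq:choice}, both $A_1 + B_1$ and $A_2 + B_2$ are at most
    $\delta/8$. For $X,Y \ge 0$ with $X+Y \le \delta/8$ we have
    \[
        \big((1+X)(1+Y)\big)^{1/r} \le e^{(X+Y)/r} \le 1 + (1+\delta/8)(X+Y)/r \le 2 .
    \]
    By~\eqref{eq:common}, \eqref{eq:rest} and~\eqref{eq:choice}, the left-hand side of~\eqref{eq:potential} is thus at
    most
    \[
        1 + \Big(1+\frac{\delta}{8}\Big)\Big(1-\frac{\delta}{2}\Big) \frac{D}{r} + 2 (w-1) \lambda^2
        \le 1 + \Big(1 - \frac{3\delta}{8}\Big) \frac{D}{r} + \frac{\delta D}{8}
        \le 1 + \Big(1 - \frac{\delta}{8}\Big) \frac{D}{r},
    \]
    where we used the upper bound in~\eqref{eq:range}. The right-hand side of~\eqref{eq:potential} is at least
    \[
        (1+D)^{1/r} \ge 1 + \frac{\ln(1+D)}{r} \ge 1 + \Big(1 - \frac{D}{2}\Big)\frac{D}{r}
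        \ge 1 + \Big(1 - \frac{\delta}{8}\Big) \frac{D}{r}. \qedhere
    \]
\end{proof}

\begin{lemma}
    \label{lem:juntas}
    For all nonnegative functions $f,g$ there are nonnegative functions $h_I$, $I \subseteq [n]$, such that $h_I$
    depends only on the coordinates in $I$ and
    \[
        T_{1-\eps}(f*g) = \sum_{I \subseteq [n]} h_I , \qquad
        \sum_{I \subseteq [n]} w^{|I|} \, \|\hat h_I\|_1 \le \|f\|_2 \|g\|_2 .
    \]
\end{lemma}
\begin{proof}
    Apply Lemma~\ref{lem:step} to $(f,g)$ with $i=1$, then to each of the three resulting pairs with $i=2$, and so on.
    This produces pairs $(f_\omega,g_\omega)$ of nonnegative functions, indexed by $\omega \in \{1,2,3\}^n$, that depend
    only on the coordinates in $I(\omega) := \{i : \omega_i = 3\}$ and satisfy
    \[
        T_{1-\delta}(f*g) = \sum_\omega f_\omega * g_\omega, \qquad
        \sum_\omega w^{|I(\omega)|} \|f_\omega\|_r \|g_\omega\|_r \le \|f\|_r\|g\|_r \le \|f\|_2 \|g\|_2 .
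    \]
    Let $\rho := (1-\eps)/(1-\delta)$ and note that $\rho \le 1 - \delta = r-1$. Define $h_I$ as the sum of the
    functions $T_\rho(f_\omega * g_\omega)$ with $I(\omega) = I$. These functions have the required sum. By the
    Cauchy--Schwarz inequality and~\eqref{eq:bonami},
    \[
        \sum_S \rho^{|S|} \, |\hat f_\omega(S)| \, |\hat g_\omega(S)| \le \|f_\omega\|_r \|g_\omega\|_r ,
    \]
    which gives the claimed bound.
\end{proof}

\noindent
A \emph{pseudo-expectation of degree $d$} is a linear functional $L$ on the functions on $\cube$ such that $L(1) = 1$,
$|L(\chi_S)| \le 1$ for all $S$, and $L(h) \ge 0$ for every nonnegative $h$ that depends on at most $d$ coordinates. We
set
\[
    \SA_d(H) := \big\{ (L(\chi_S))_{S \in H} : L \text{ is a pseudo-expectation of degree } d \big\} .
\]
This is the usual Sherali--Adams relaxation whenever all sets in $H$ have size at most $d$. For $d \le n$ its extension
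complexity is at most $\binom{n}{d} 2^d + 2|H|$.

For $x \in \R^H$ let $T_\rho x := (\rho^{|S|} x_S)_{S \in H}$. For $b \in \cube$, the \emph{switching} of $x$ by $b$ is
$b \cdot x := (\chi_S(b) x_S)_{S \in H}$. The polytope $P_H$ is invariant under switchings, but a relaxation of it need
not be. Our main result is the following.

\begin{theorem}
    \label{thm:main}
    Let $H$ be a nonempty family of nonempty subsets of $[n]$, let $Q \supseteq P_H$ be a polyhedron with
    $\xc(Q) \le N$, and let $\eta > 0$. For every $x \in \SA_d(H)$ and a uniformly random $b \in \cube$,
    \[
        \Pr \big[ \, b \cdot T_{1-\eps} x \notin (1+\eta) Q \, \big] \le \frac{(N+1)(|H|+1)}{\eta} \, w^{-d} .
    \]
\end{theorem}
\begin{proof}
    Let $L$ be a pseudo-expectation of degree $d$ that defines $x$, and write $\chi(y) := (\chi_S(y))_{S \in H}$.
    Averaging $\chi(y)$ with the density $1 \pm \chi_S(y)$ shows that $P_H$ contains all unit vectors and their
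    negatives. In particular, $0$ is an interior point of $Q$.

    Call $b$ \emph{bad} if $b \cdot T_{1-\eps}x \notin (1+\eta)Q$. For bad $b$, there is an affine function $\ell_b$
    that is nonnegative on $Q$ and satisfies $\ell_b(0) = 1$ and $\ell_b(b \cdot T_{1-\eps} x) < -\eta$. Evaluating at
    the unit vectors and their negatives shows that its coefficients lie in $[-1,1]$. For all other $b$, put
    $\ell_b := 0$. In both cases $p_b(y) := \ell_b(\chi(y))$ takes values in $[0,|H|+1]$.

    We now use the factorization of Yannakakis~\cite{Yannakakis}. Let $Q = \pi(R)$ for an affine map $\pi$ and a
    polyhedron $R$ with at most $N$ facets. For each $y$ choose a point of $R$ that is mapped to $\chi(y)$. Let
    $g_j(y) \ge 0$ be its slack in the $j$th facet inequality, and let $g_0 := 1$. If $R$ has fewer than $N$ facets,
    set the remaining $g_j$ to zero. Since $\ell_b \circ \pi$ is nonnegative on $R$, Farkas' lemma yields numbers
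    $f_j(b) \ge 0$ with
    \[
        p_b(y) = \sum_{j=0}^N f_j(b) \, g_j(y) \qquad \text{for all } b,y \in \cube .
    \]
    As all terms are nonnegative, $\|f_j\|_2 \|g_j\|_2 \le \max_{b,y} f_j(b) g_j(y) \le |H|+1$.

    The number $\ell_b(b \cdot T_{1-\eps}x)$ is the value of $L$ on the function $z \mapsto (T_{1-\eps} p_b)(bz)$.
    Averaging over $b$ gives
    \[
        - \eta \Pr[b \text{ is bad}] \ge \E_b \, \ell_b(b \cdot T_{1-\eps}x)
        = \sum_{j=0}^N L\big( T_{1-\eps} (f_j * g_j) \big) .
    \]
    Decompose $T_{1-\eps}(f_j * g_j)$ as in Lemma~\ref{lem:juntas}. We have $L(h_I) \ge 0$ if $|I| \le d$, and
    $L(h_I) \ge - \|\hat h_I\|_1$ otherwise. Hence each of the $N+1$ summands is at least
    $-w^{-d} \|f_j\|_2 \|g_j\|_2 \ge - w^{-d} (|H|+1)$.
\end{proof}

\noindent
The case $k=2$ of the next statement is~\eqref{eq:intro}.

\begin{corollary}
    \label{cor:uniform}
    For every $k \ge 1$ and $\gamma > 0$ there is a constant $C$ with the following property. If all sets in $H$ have
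    size $k$ and $P_H \subseteq Q \subseteq \alpha P_H$, then $\SA_d(H) \subseteq (1+\gamma) \alpha P_H$ for all
    $d \ge C \log \xc(Q)$.
\end{corollary}
\begin{proof}
    Choose $\eps,\eta > 0$ with $(1+\eta)(1-\eps)^{-k} \le 1+\gamma$. Since $Q$ is a polytope of dimension $|H|$, the
    number $N := \xc(Q)$ is at least $\max\{2,|H|\}$. So for a suitable $C$, the bound in Theorem~\ref{thm:main} is
    less than $1$. For every $x \in \SA_d(H)$ there is then a $b$ with
    $(1-\eps)^k \, b \cdot x \in (1+\eta) \alpha P_H$. The claim follows because $P_H$ is invariant under switchings.
\end{proof}

\noindent
The logarithm cannot be improved. Let $H$ be the edge set of $K_n$, so that $\xc(P_H) \le 2^n$, and let $2 \le d \le n$
be even. The uniform distributions on the vectors with coordinate sum zero, taken on all sets of $d$ coordinates, are
consistent with each other. They give a point $x \in \SA_d(H)$ with all entries equal to $-1/(d-1)$. Since
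$\sum_{i<j} y_i y_j \ge -n/2$ on $\cube$, this point lies in $\alpha P_H$ only if $\alpha \ge (n-1)/(d-1)$. The same
example shows that Corollary~\ref{cor:uniform} contains the exponential lower bound for $\corr(n)$, though with a much
smaller base than in~\cite{KW}.

For sets of different sizes it is more convenient to speak about objective functions. If $\hat p$ is supported on
$H \cup \{\emptyset\}$, let $\mathrm{val}_Q(p)$ be the supremum of $\hat p(\emptyset) + \sum_{S \in H} \hat p(S) x_S$
over $x \in Q$. This is the upper bound on $\max p$ that the relaxation $Q$ provides. Let $p^b(y) := p(by)$.

\begin{corollary}
    \label{cor:csp}
    In the setting of Theorem~\ref{thm:main}, let $\hat p$ be supported on $H \cup \{\emptyset\}$. Suppose that $p$ is a
    sum of nonnegative functions, each depending on at most $k \le d$ coordinates. For every pseudo-expectation $L$ of
    degree $d$,
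    \[
        \mathrm{val}_Q(p^b) \ge \frac{(1-\eps/2)^k}{1+\eta} \, L(p)
    \]
    holds for all but a fraction $(N+1)(|H|+1) w^{-d}/\eta$ of the vectors $b \in \cube$.
\end{corollary}
\begin{proof}
    Let $x$ be the point defined by $L$. If $b \cdot T_{1-\eps}x/(1+\eta)$ lies in $Q$, then evaluating at this point
    gives
    \[
        \mathrm{val}_Q(p^b) \ge \frac{\eta \, \E p + L(T_{1-\eps}p)}{1+\eta} \ge \frac{L(T_{1-\eps}p)}{1+\eta}.
    \]
    For each summand $q$ of $p$, the function $T_{1-\eps} q - (1-\eps/2)^k q$ is nonnegative and depends on at most $k$
    coordinates. Hence $L(T_{1-\eps}p) \ge (1-\eps/2)^k L(p)$.
\end{proof}

\section{An Application to Stable Set Polytopes}

\noindent
Let $\stab(G)$ be the convex hull of the characteristic vectors of the stable sets of a graph $G$. We call a polyhedron
$Q \supseteq \stab(G)$ a \emph{relaxation with ratio $\alpha$} if, for every nonnegative linear objective, the supremum
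over $Q$ is at most $\alpha$ times the maximum over $\stab(G)$. Note that $Q$ may depend on $G$ in an arbitrary way.

Part~(i) of the next theorem is a simple variant of the greedy construction in~\cite{BFPSv}. For part~(ii) we combine
Corollary~\ref{cor:csp} with two standard tools: the conflict graph of Feige et al.~\cite{FGLSS}, and the
pseudo-expectations for linear equations of Grigoriev~\cite{Grigoriev} and Schoenebeck~\cite{Schoenebeck}, applied to
constraints given by codes as in Tulsiani~\cite{Tulsiani}.

\begin{theorem}
    \label{thm:stable}
    \begin{enumerate}
        \item[(i)] For every graph $G$ with $n$ nodes and every integer $\alpha \ge 1$, there is a relaxation of
        $\stab(G)$ with ratio $2\alpha$ and extension complexity at most $2n + (e\alpha^2)^{\lceil n/\alpha^2 \rceil}$.
        \item[(ii)] For every $\theta \in (0,1/2)$ there is an $\alpha_0$ such that the following holds whenever
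        $\alpha_0 \le \alpha \le n^{1/2-\theta}$. There is a graph $G$ with $n$ nodes for which every relaxation of
        $\stab(G)$ with ratio $\alpha$ has extension complexity greater than $2^{n/\alpha^{2+\theta}}$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    (i) Let $s := \lceil n/\alpha^2 \rceil$. Remove stable sets with more than $\alpha s$ nodes from $G$ as long as
    possible. Fewer than $\alpha$ sets are removed. Let $U$ be their union and $W$ the set of remaining nodes. Let
    $P \subseteq \R^W$ be the convex hull of the stable sets in $W$ of size at most $s$, and put
    $Q := [0,1]^U \times \alpha P$. Every stable set in $W$ is a disjoint union of $\alpha$ possibly empty stable sets
    of size at most $s$, so $\stab(G) \subseteq Q$. Each of the two factors contributes at most $\alpha$ times the
    optimum to a nonnegative objective. Finally, $P$ has at most $(en/s)^s \le (e\alpha^2)^s$ vertices.

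    (ii) Set $\zeta := \theta/8$, $\eps := \zeta/2$ and $\ell := \lceil 2/\zeta \rceil$, as well as
    \[
        k := \Big\lceil \frac{\log_2 \alpha}{1-\zeta} \Big\rceil, \qquad
        v := \Big\lfloor \frac{n}{4^k} \Big\rfloor, \qquad
        m := 2^k v, \qquad
        d := \big\lfloor v \, 2^{-\zeta k}/2 \big\rfloor, \qquad
        Z := \frac{n}{\alpha^{2+\theta}} .
    \]
    Throughout, $\alpha_0$ is large in terms of $\theta$, and hence so are $k$ and $n$. We have $Z \ge n^\theta$ and
    $2^{(2+\zeta)k} \le 8 \alpha^{2+\theta/2}$. It follows that
    \begin{equation}
        \label{eq:degree}
        d \ge \alpha^{\theta/2} Z/64 \ge k .
    \end{equation}

    We first construct a system of constraints. Identify $\mathbb{F}_2^k$ with the subsets of $[k]$. Let $K$ be an
    inclusion-maximal subspace whose nonzero members all have more than $2\ell$ elements. By maximality every vector is
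    within distance $2\ell$ of $K$, so $|K| \ge 2^k/(k+1)^{2\ell}$. For $j \in [m]$ and $i \in [k]$, choose indices
    $q_{ji} \in [v]$ and signs $c_{ji} \in \{-1,1\}$ independently and uniformly. We say that $y \in \{-1,1\}^v$
    \emph{satisfies} constraint $j$ if
    \[
        \prod_{i \in J} y_{q_{ji}} = \prod_{i \in J} c_{ji} \qquad \text{for all } J \in K .
    \]
    Let $p(y)$ be the number of satisfied constraints. With positive probability, the following two properties hold.
    \begin{enumerate}
        \item[(a)] $p(y) \le 6m/|K|$ for all $y$.
        \item[(b)] Any $t \le 2d$ constraints involve at least $(k-\ell)t$ distinct variables.
    \end{enumerate}
    Indeed, for fixed $y$ the number $p(y)$ is binomially distributed with mean $m/|K| \ge v$. By Chernoff's bound, (a)
    fails with probability at most $2^v 2^{-6v}$. If (b) fails for some $t$ constraints, then at least $\ell t$ of their
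    $kt$ indices repeat an earlier one. For a given $t \ge 1$ this has probability at most
    \[
        \binom{m}{t} \binom{kt}{\ell t} \Big( \frac{kt}{v} \Big)^{\ell t}
        \le \Big( e \, 2^k k^{2\ell} (t/v)^{\ell-1} \Big)^t \le 4^{-t},
    \]
    because $t/v \le 2^{-\zeta k}$ and $\zeta(\ell-1) \ge 3/2$. We fix a system satisfying (a) and (b).

    Next, we define a pseudo-expectation. A \emph{derivation} is an element $(J_1,\dotsc,J_m)$ of the group $K^m$, and
    its \emph{length} is the number of nonempty $J_j$. Its \emph{result} is the set of variables that occur an odd
    number of times among the $q_{ji}$ with $i \in J_j$. Its \emph{sign} is the product of the corresponding $c_{ji}$.
    Result and sign are group homomorphisms.

    A derivation of length $t \le 2d$ has a result with at least $t$ elements. To see this, note that by (b), at most
    $2\ell t$ of the $kt$ positions of its constraints hold a variable that occurs more than once in these positions,
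    whereas the derivation selects at least $(2\ell+1)t$ positions. In particular, two derivations of length at most $d$
    with the same result are equal. Let $L(\chi_S)$ be the sign of the derivation of length at most $d$ with result $S$
    if there is one, and $0$ otherwise.

    For a set $I$ of at most $d$ variables, the derivations of length at most $d$ whose result is contained in $I$ form
    a subgroup: the sum of two of them has length at most $2d$, and hence at most $|I|$. Therefore the equations
    ``$\chi_S(y)$ equals the sign'' for these derivations are consistent, and on functions of the variables in $I$, the
    functional $L$ is the average over their solutions. So $L$ is a pseudo-expectation of degree $d$. Taking for $I$ the
    variables of a single constraint shows that $L(p) = m$.

    The graph $G$ has a node $(j,a)$ for every constraint $j$ and every assignment $a$ to the variables of that
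    constraint. Two nodes are adjacent if their assignments contradict each other. There are at most $2^k m \le n$ such
    nodes, and we add isolated nodes to reach $n$. For $b \in \{-1,1\}^v$, give $(j,a)$ weight $1$ if the coordinatewise
    product of $a$ and $b$ satisfies constraint $j$, and give all other nodes weight $0$. The assignments in a stable
    set extend to a common $y$ and belong to different constraints. By (a), every stable set thus has weight at most
    $6m/|K|$.

    Let $H$ be the family of nonempty sets of variables that are contained in some constraint, so that $|H| \le n$.
    There is an affine map $\Phi$ that sends each vertex $(\chi_S(y))_{S \in H}$ of $P_H$ to the characteristic vector
    of the stable set of all nodes $(j,a)$ that agree with $y$. This stable set has weight $p^b(y)$.

    Suppose now that $Q$ is a relaxation of $\stab(G)$ with $N := \xc(Q) \le 2^Z$. Then $Q' := \Phi^{-1}(Q)$ contains
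    $P_H$ and satisfies $\xc(Q') \le N$. By~\eqref{eq:degree} we have $(N+1)(|H|+1) \le 2^{2Z+1} < w^d$. So
    Corollary~\ref{cor:csp} with $\eta = 1$ provides a $b$ for which the supremum of the weight over $Q$ is at least
    $\mathrm{val}_{Q'}(p^b) \ge (1-\eps/2)^k m/2$. Since $1 - \eps/2 \ge 2^{-\zeta/2}$, the ratio of $Q$ is at least
    \[
        \frac{(1-\eps/2)^k \, |K|}{12} \ge \frac{2^{(1-\zeta/2)k}}{12 (k+1)^{2\ell}} > 2^{(1-\zeta)k} \ge \alpha .
        \qedhere
    \]
\end{proof}

\section{Remarks on Related Results}

\subsubsection*{Rectangles and Nonnegative Juntas}

\noindent
If $f$ and $g$ are indicator functions, then $T_{1-\eps}(f*g)(z)$ is the probability that a uniformly random $y$ and a
noisy copy of $yz$ form a pair in a given combinatorial rectangle. By Lemma~\ref{lem:juntas}, this probability is within
$w^{-d}$ of a sum of nonnegative functions of $d$ variables. The strategy of decomposing rectangles in this way is due
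to~\cite{CLRS,GLMWZ,KMR}. In~\cite{GLMWZ,KMR}, each bit of $z$ is encoded by a gadget with logarithmically many input
bits. Gadgets of constant size were used for particular functions in~\cite{GJW,Pabbaraju}. We took the idea of passing
to a noisy objective function from~\cite{KL}, where it is used together with an enlargement of the instance. Our lemma
shows that noise alone suffices for linear programs. Some noise is needed: for $f = g = 1 + \chi_{[n]}$, no nonzero
nonnegative function of fewer than $n$ variables is bounded from above by $f*g = 1 + \chi_{[n]}$.

\subsubsection*{Random Instances}

\noindent
Corollary~\ref{cor:csp} holds for most switchings, not just for one. It therefore applies to every distribution of
constraint satisfaction problems of bounded arity that is invariant under negating variables, such as random $k$-SAT.
With high probability, a linear program of size $N$ gives no better bound on such an instance than the Sherali--Adams
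relaxation of degree $O_\eps(\log (Nn))$, up to a factor $1 + O(k\eps)$. This remains true if the program is chosen after
the scopes of the constraints are known. Earlier lower bounds for extended formulations on random instances were obtained
by Brown-Cohen and Raghavendra~\cite{BCR}.

\subsubsection*{Limits of the Method}

\noindent
Our constant satisfies $1/\log w = 2^{O(1/\eps^2)}$, and we have not tried to improve it. The method is therefore suited
to approximation within a constant factor or worse. It does not characterize the exact extension complexity of $P_H$,
and it does not provide the simple proof of Rothvo{\ss}' theorem on the matching polytope~\cite{Rothvoss} asked for
in~\cite{KW}. We also do not know whether the analogue of~\eqref{eq:intro} holds for semidefinite extended formulations
and the sum-of-squares hierarchy.

\begin{thebibliography}{99}

\bibitem{FMPTW}
S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, R.~de~Wolf, Exponential lower bounds for polytopes in combinatorial
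optimization, J. ACM 62~(2) (2015) 17.

\bibitem{KW}
V.~Kaibel, S.~Weltge, A short proof that the extension complexity of the correlation polytope grows exponentially,
Discrete Comput. Geom. 53~(2) (2015) 397--401.

\bibitem{BFPSt}
G.~Braun, S.~Fiorini, S.~Pokutta, D.~Steurer, Approximation limits of linear programs (beyond hierarchies), Math. Oper.
Res. 40~(3) (2015) 756--772.

\bibitem{BM}
M.~Braverman, A.~Moitra, An information complexity approach to extended formulations, in: STOC, 2013.

\bibitem{DeSimone}
C.~De~Simone, The cut polytope and the Boolean quadric polytope, Discrete Math. 79 (1990) 71--75.

\bibitem{SA}
H.~D. Sherali, W.~P. Adams, A hierarchy of relaxations between the continuous and convex hull representations for
zero-one programming problems, SIAM J. Discrete Math. 3~(3) (1990) 411--430.

\bibitem{CLRS}
S.~O. Chan, J.~R. Lee, P.~Raghavendra, D.~Steurer, Approximate constraint satisfaction requires large LP relaxations,
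J. ACM 63~(4) (2016) 34.

\bibitem{KMR}
P.~K. Kothari, R.~Meka, P.~Raghavendra, Approximating rectangles by juntas and weakly-exponential lower bounds for LP
relaxations of CSPs, in: STOC, 2017; arXiv:1610.02704.

\bibitem{GLMWZ}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, D.~Zuckerman, Rectangles are nonnegative juntas, SIAM J. Comput. 45~(5)
(2016) 1835--1869.

\bibitem{KL}
P.~K. Kothari, A.~D. Lin, Exponential lower bounds on semidefinite programming relaxations for CSPs, arXiv:2612.02300
(2026).

\bibitem{BFPSv}
A.~Bazzi, S.~Fiorini, S.~Pokutta, O.~Svensson, No small linear program approximates vertex cover within a factor
$2-\eps$, Math. Oper. Res. 44~(1) (2019) 147--172.

\bibitem{Bonami}
A.~Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, Ann. Inst. Fourier 20~(2) (1970) 335--402.

\bibitem{ODonnell}
R.~O'Donnell, Analysis of Boolean Functions, Cambridge University Press, 2014.

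\bibitem{Yannakakis}
M.~Yannakakis, Expressing combinatorial optimization problems by linear programs, J. Comput. Syst. Sci. 43~(3) (1991)
441--466.

\bibitem{FGLSS}
U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, M.~Szegedy, Interactive proofs and the hardness of approximating
cliques, J. ACM 43~(2) (1996) 268--292.

\bibitem{Grigoriev}
D.~Grigoriev, Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity, Theoret. Comput. Sci.
259 (2001) 613--622.

\bibitem{Schoenebeck}
G.~Schoenebeck, Linear level Lasserre lower bounds for certain $k$-CSPs, in: FOCS, 2008.

\bibitem{Tulsiani}
M.~Tulsiani, CSP gaps and reductions in the Lasserre hierarchy, in: STOC, 2009.

\bibitem{GJW}
M.~G\"o\"os, R.~Jain, T.~Watson, Extension complexity of independent set polytopes, SIAM J. Comput. 47~(1) (2018)
241--269.

\bibitem{Pabbaraju}
C.~Pabbaraju, Optimal unambiguous DNFs and Alon--Saks--Seymour, arXiv:2608.02533 (2026).

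\bibitem{BCR}
J.~Brown-Cohen, P.~Raghavendra, Extended formulation lower bounds for refuting random CSPs, in: SODA, 2020.

\bibitem{Rothvoss}
T.~Rothvo{\ss}, The matching polytope has exponential extension complexity, J. ACM 64~(6) (2017) 41.

\end{thebibliography}

\end{document}
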